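# The failure of asymptotic completeness at the critical decay rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Asymptotic completeness says that a quantum many-body system eventually separates into bound clusters that move independently. Enss (for three bodies) and Dereziński (for any number) proved it for pair potentials whose long-range parts decay at a rate $\mu>\sqrt3-1$. We treat the critical rate $\mu=\sqrt3-1$ itself, and show that completeness fails there for three particles in every dimension $d\ge2$. The missing states lie at the front face of a quasihomogeneous blowup of a collision plane at infinity. At the critical rate, the model problem on that face has no small parameter. We solve it exactly when the speed of the third particle is known, and then arrange for the other two particles to measure that speed as they separate.

**Contents.** 1. Introduction. 2. Main theorem. 3. Outline of proof. 4. Step one. 5. Step two. 6. Step three. 7. Finishing the main proof. Notation. References.

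## 1. Introduction

Three quantum particles in $\mathbb R^d$, with masses $m_j>0$ and positions $r_j$, are governed by the Hamiltonian
$$H=-\sum_{j=1}^3\frac1{2m_j}\Delta_{r_j}+\sum_{j<k}V_{jk}(r_j-r_k),\tag{1.1}$$
from which we remove the center of mass. We say that a pair potential has *decay rate* $\mu>0$ if it is a sum $V^{\rm l}+V^{\rm s}$ of smooth real functions with
$$|\partial^\alpha V^{\rm l}(x)|\le C_\alpha\langle x\rangle^{-\mu-|\alpha|}\ \text{ for all }\alpha,\qquad |V^{\rm s}(x)|\le C\langle x\rangle^{-\gamma}\ \text{ for some }\gamma>1.\tag{1.2}$$

Three kinds of motion are expected as $t\to\infty$. The particles may stay bound together, a bound pair may leave the third particle, or all three may separate with distinct velocities. The system is *asymptotically complete* if these motions span the Hilbert space. By [En89, De93], this is always so when
$$\mu>\mu_*:=\sqrt3-1.$$

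We show that a fourth kind of motion is possible when $\mu=\mu_*$.

**Theorem** (Heuristic version). *At the critical rate, a departing particle can hold the other two exactly at their dissociation threshold forever. Their distance grows like $t^{\mu_*}$.*

The precise version is Theorem 2. It has the following consequence.

**Theorem 1** (Incompleteness at the critical rate). *Let $d\ge2$, and let the masses be arbitrary. There are pair potentials satisfying (1.2) with $\mu=\sqrt3-1$ and $\gamma=4/3$ for which $H$ is not asymptotically complete. The space of states orthogonal to all eigenvectors and all channels is infinite-dimensional.*

These potentials also have every smaller decay rate, and noninteracting particles can be added. So, for $d\ge2$ and $N\ge3$, completeness holds for all $N$-body systems of decay rate $\mu$ if and only if $\mu>\sqrt3-1$.

*Remark.* We do not treat $d=1$. Nor do we know whether the short-range part of our example can be dispensed with.

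### 1.1. Discussion of theorem

This subsection is heuristic. A pair with zero internal energy, attracted by a potential of size $|x|^{-\nu}$, separates to a distance $R\sim t^{2/(2+\nu)}$. Its wave number is then $K\sim R/t$. A third particle at distance $\sim t$ exerts a force $O(t^{-1-\mu})$, which displaces the relative position by $O(t^{1-\mu})$. Measured in wavelengths, this displacement is
$$Kt^{1-\mu}\sim t^{\frac2{2+\nu}-\mu}.\tag{1.3}$$

Take $\nu=\mu$. If $\mu>\mu_*$, then (1.3) decays and the third particle is negligible. If $\mu<\mu_*$, then (1.3) is a large parameter, which an approximate construction could exploit. If $\mu=\mu_*$, the third particle supplies only a bounded phase each time $t$ doubles.

To remain at the threshold, the pair must halve its spread in energy each time $t$ doubles. Equivalently, its wave packet must double in duration. There are two obstacles to doing this with bounded phases.

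1. Any fixed loss per doubling eventually destroys the state, so the doubling has to be asymptotically exact.
2. An exact mechanism has to be synchronized with the third particle. But that particle's speed $v$ has a continuous distribution, and one potential must serve a set of speeds of positive measure.

The second obstacle is the reason for requiring $d\ge2$. We use transverse directions to store increasingly accurate estimates of $v$.

### 1.2. Previous work

#### 1.2.1. Classical results

Short-range completeness for any number of particles is due to Sigal–Soffer [SS87], with a second proof by Graf [Gr90]. The exponent $\sqrt3-1$ appeared in Enss's work on three particles [En89], and Dereziński [De93] reached it for all $N$. The book [DG97] covers this theory.

#### 1.2.2. Slower decay

Wang [Wa92], Gérard [Gé93] and Skibsted [Sk03] proved three-body completeness for slower decay under further hypotheses, such as lower bounds, virial conditions, or a definite sign. See the discussion in [Sk22, §2.1]. A preprint of Kitada [Kd15] asserts completeness for $\mu>1/2$ under assumptions that exclude short-range parts, so it does not apply to our example.

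The closest antecedent of Theorem 1 is Yafaev's construction [Ya96] of additional channels for $\mu<1/2$. Soffer's review [So24] raises the possibility of new channels, carried by self-similar solutions, for $\mu\le\sqrt3-1$.

#### 1.2.3. Related methods

The blowup of §2.1 resembles one in the work of Lohr, Oltman, Sussman and Zou on forward scattering [LOSZ26]. They blow up a direction at infinity, choosing the homogeneity so that the ratio of two competing oscillations stops oscillating. They then solve a dilation-invariant model problem on the new face, and remove the remaining error abstractly. Here the analogous oscillations are a zero-energy wave and the same wave displaced by the third particle.

Several tools come from elsewhere:

- the gauge transformation familiar from Stark Hamiltonians [AH77];
- smooth windows of the kind used in local Fourier bases [CM91];
- quantum phase estimation [Kv95, CEMM98];
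- Kogelnik's coupled-wave theory of thick holograms [Ko69].

We prove what we need about each.

## 2. Main theorem

### 2.1. The blowup

We take $V_{23}=0$. In mass-scaled Jacobi coordinates $x,y\in\mathbb R^d$,
$$H=-\tfrac12\Delta_x-\tfrac12\Delta_y+V(x)+W(y-\kappa x).\tag{2.1}$$
Here $\kappa>0$ depends on the masses, $x$ is a multiple of $r_1-r_2$, and $V,W$ are dilates of $V_{12},V_{13}$.

In the radial compactification of $\mathbb R^{2d}$, all curves with $|x|=o(|y|)$ approach the boundary of the collision plane $\{x=0\}$. We separate them by means of the coordinate $\hat x=x/|y|^\mu$. The corresponding blowup has a front face parametrized by $(\hat x,y/|y|)$. Bound pairs have $\hat x\to0$, and free particles have $|\hat x|\to\infty$. Our states will have $|\hat x|\asymp1$.

### 2.2. Function spaces and channels

Let $S^a$ be the space of smooth real functions with $\partial^\alpha f=O(\langle x\rangle^{a-|\alpha|})$ for all $\alpha$. Unlabeled norms of functions are $L^2$ norms.

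Call $\Psi$ a *channel state* if $e^{-itH}\Psi$ is asymptotic in norm, as $t\to+\infty$, to one of the following.

- A product $\varphi\otimes g(t)$. Here $\varphi$ is an eigenfunction of the internal Hamiltonian of one pair, and $g(t)$ is bounded in $L^2$ of the complementary Jacobi coordinate.
- A modified free wave $e^{-i\Sigma(t,-i\nabla)}g$. Here $\Sigma$ is real, and $t^{-1}\nabla_\zeta\Sigma(t,\zeta)\to\zeta$ locally uniformly on an open subset of $\mathbb R^{2d}$ of full measure.

This includes the ranges of the usual modified wave operators, in particular Dollard's. Completeness therefore implies that eigenvectors and channel states span a dense subspace.

### 2.3. Theorem statement

The proof allows the two pairs to have different rates, provided that the exponent in (1.3) vanishes.

**Theorem 2.** *Let $d\ge2$ and $\kappa>0$, and let*
$$\tfrac12<\mu<1,\qquad \nu=\frac2\mu-2,\qquad 1<\gamma<\frac1\mu.$$
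*There exist $V^{\rm l}\in S^{-\nu}$, $W\in S^{-\mu}$ and a smooth real $V^{\rm s}=O(\langle x\rangle^{-\gamma})$ such that (2.1), with $V=V^{\rm l}+V^{\rm s}$, has the following property.*

*There are a ball $\mathcal O\Subset\mathbb R^d\setminus\{0\}$, a constant $C$, and a linear isometry $\Omega:L^2(\mathcal O)\to L^2(\mathbb R^{2d})$ such that every $\Psi\in\operatorname{Ran}\Omega$ satisfies*
$$\lim_{t\to\infty}\|(1-\mathbf 1_{\mathcal E_t})e^{-itH}\Psi\|=0,\qquad \mathcal E_t=\{C^{-1}t^\mu\le|x|\le Ct^\mu,\ y/t\in\mathcal O\}.\tag{2.2}$$

*Proof of Theorem 1 from Theorem 2.* For $\mu=\sqrt3-1$ we have $\nu=\mu$ and $1/\mu>4/3$. On $\mathcal E_t$, all three interparticle distances tend to infinity. So the mass in $\mathcal E_t$ of an eigenvector, or of a product $\varphi\otimes g(t)$, tends to zero.

For a modified free wave, use the fact that $\Sigma(t,\zeta)-\Sigma(t,\zeta-a/t)\to a\cdot\zeta$ for almost every $\zeta$. It shows that the characteristic function of $(x,y)/t$ converges to that of the momentum distribution $|\hat g|^2d\zeta$. This distribution gives no mass to a proper subspace, while $x/t\to0$ on $\mathcal E_t$. So again the mass in $\mathcal E_t$ tends to zero.

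By (2.2) and unitarity, $\operatorname{Ran}\Omega$ is orthogonal to all eigenvectors and channel states. ∎

**Example.** If $\mu=2/3$, then $\nu=1$. So a pair whose potential has Coulomb decay can be held at its threshold by an interaction of decay rate exactly $2/3$.

## 3. Outline of proof

Fix $\mu,\nu,\gamma$ as in Theorem 2. Write $x=(x_1,x')$, with $x'=(x_2,\dots,x_d)$.

### 3.1. The reduced operator

For a function $B\in S^{1-\mu}(\mathbb R)$ to be chosen, we take symbols $V^{\rm l}\in S^{-\nu}$ and $W\in S^{-\mu}$ with
$$\begin{aligned}V^{\rm l}(x)&=-\tfrac12x_1^{-\nu}&&\text{for }x_1\ge\max(1,|x'|),\\ W(z)&=\kappa^{-1}B'(z_2)&&\text{for }z_2\ge\max(1,|z|/2).\end{aligned}\tag{3.1}$$
Thus the pair separates along $e_1$ and is pushed along $e_2$. Setting $y_2=vt$ and changing gauge, as we do rigorously in §7, leads to the operator
$$P_v=i\partial_t+\tfrac12\Delta_x+i\dot\beta\,\partial_{x_2}-V(x),\qquad \beta(t)=v^{-2}B(vt).\tag{3.2}$$
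We need approximate solutions of $P_vu=0$ for all $v$ in an interval, with $V$ and $B$ independent of $v$.

### 3.2. The model problem

Our approximate solution is a sum of narrow beams, which we call *tracks*. Each track carries a scalar function of time. Thin gratings in $V^{\rm s}$ mix and deflect the tracks. A deflection changes the travel time and also imprints a phase proportional to $\beta(t)$. The following definitions record these effects.

Fix $1<\Lambda\le2$, $0<t_0<t_0'<\Lambda t_0$, and $0<\eta\le1/10$. Put $t_n=\Lambda^nt_0$ and $t_n'=\Lambda^nt_0'$.

**Definition.** A *circuit* consists of the following data for each $n\ge0$.

- A finite set $\mathcal J_n$ of tracks, with $|\mathcal J_n|\le e^{o(n)}$, and an isometry $U_n:\mathbb C^{\mathcal J_n}\to\mathbb C^{\mathcal J_{n+1}}$.
- A smooth real function $b_n$, supported within $\eta\Lambda^n$ of $t_n'$, with $|b_n^{(a)}|\le C_a\Lambda^{-na}$ for all $a\ge0$.
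- Real numbers $\tau_j,\tau_j',q_j$ for $j\in\mathcal J_{n+1}$, depending also on $n$, with
$$|\tau_j-(t_n'-t_n)|\le\eta\Lambda^n,\qquad|\tau_j'-(t_{n+1}-t_n')|\le\eta\Lambda^n,\qquad|q_j|\le\eta.$$

Its $n$th *cell* is the isometry $\mathcal C_n(v):L^2(\mathbb R;\mathbb C^{\mathcal J_n})\to L^2(\mathbb R;\mathbb C^{\mathcal J_{n+1}})$ given by
$$(\mathcal C_n(v)\psi)_j(t+\tau_j+\tau_j')=\exp\!\big(iq_jv^{-2}b_n(v(t+\tau_j))\big)\,(U_n\psi)_j(t).\tag{3.3}$$

**Definition.** Let $I=[1-\varepsilon,1+\varepsilon]$, with $0<\varepsilon\le\eta$. A *surviving signal* is a sequence of smooth maps $\psi_n:\mathbb R_t\times I_v\to\mathbb C^{\mathcal J_n}$ with these properties.

- **(S1)** $\psi_n(\cdot;v)$ has norm one and is supported within $\eta\Lambda^n$ of $t_n$.
- **(S2)** $\sup|(\Lambda^n\partial_t)^a\partial_v^{a'}\psi_n|\le\Lambda^{-n/2}e^{o(n)}$ for each $a,a'$.
- **(S3)** $\sum_n\sup_{v\in I}\|\psi_{n+1}-\mathcal C_n(v)\psi_n\|<\infty$.

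We may also place a constant unitary matrix at the exit of a cell. It can be absorbed into $U_{n+1}$ by rotating $\psi_{n+1}$, which preserves (S1)–(S3).

### 3.3. Specifics of steps

*Step one* constructs an operation that exactly doubles the duration of a pulse when $v$ is known. It also bounds the effect of a wrong guess for $v$.

*Step two* runs this operation alongside a measurement of $v$. The result is a circuit with a surviving signal.

*Step three* realizes the circuit by a short-range potential. Cook's method then removes all remaining errors.

## 4. Step one: stretching a pulse (the model problem at known speed)

Let $\mathbf e_{-5},\dots,\mathbf e_5$ be the standard basis of $\mathbb C^{11}$. On $L^2(\mathbb R_s;\mathbb C^{11})$, define
$$(\mathcal D\phi)_j(s)=\phi_j(s-j),\qquad(\mathcal R\phi)(s)=\sqrt2\,\phi(2s).$$
A *modulator* is multiplication by $e^{ib(s)A}$, where $A$ is a Hermitian matrix and $b\in C_c^\infty(\mathbb R;\mathbb R)$. A *stretcher* is a unitary operator
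$$\mathcal U=\mathcal R\,M_2^{-1}\,\mathcal D\,M_1,$$
where $M_1,M_2$ are finite products of modulators and constant unitary matrices.

Suppose that a real number $\lambda$ is assigned to each modulator. For $|\delta|\le1/2$, define $\mathcal U_\delta$ by making the replacement
$$b(s)\ \rightsquigarrow\ (1+\delta)^{-2}\,b\big((1+\delta)s+\lambda\delta\big)\tag{4.1}$$
in each of them. Let $\mathcal T_\delta\phi$ be the $\mathbf e_0$-component of $\mathcal U_\delta(\phi\mathbf e_0)$. This defines a contraction $\mathcal T_\delta$ on $L^2(\mathbb R)$.

**Proposition 4.1.** *There are a stretcher and a smooth real unit vector $\chi\in L^2(\mathbb R)$, supported in $[-1,1]$, with the following property. For any choice of the numbers $\lambda$, there are $\omega\in\mathbb R$ and $C$ such that*
$$\|\mathcal T_\delta^L\chi-e^{i\omega L\delta}\chi\|\le C\big(|\delta|^{2/3}+L|\delta|^{4/3}\big)\tag{4.2}$$
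*for all $L\ge1$ and $|\delta|\le1/2$.*

The trivial bound $CL|\delta|$ would not suffice, because a measurement lasting $L$ doublings will only give $|\delta|\approx1/L$.

### 4.1. Construction of the stretcher

**Lemma 4.2.** *Let $\mathbf n:[-3,3]\to\mathbb R^{11}$ be a smooth path of unit vectors. Some finite product $M$ of modulators and constant unitaries satisfies $M(s)\mathbf e_0=\mathbf n(s)$ for $|s|\le3$.*

*Proof.* Solve $O'=(\mathbf n'\mathbf n^T-\mathbf n\mathbf n'^T)O$ with $O(0)=1$. Then $O(s)$ is orthogonal and $O(s)\mathbf n(0)=\mathbf n(s)$.

Write $O(s)$ as the ordered product of the factors $O(rs/N)O((r-1)s/N)^{-1}$, for $r=N,\dots,1$. For large $N$, each factor is uniformly close to the identity. Let $(A_a)$ be a basis of the Hermitian matrices. The map $(b_a)\mapsto\prod_ae^{ib_aA_a}$ is a local diffeomorphism at $0$, so each factor has this form with smooth functions $b_a(s)$.

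Extend these functions to elements of $C_c^\infty(\mathbb R)$. Finally, multiply on the right by a constant unitary taking $\mathbf e_0$ to $\mathbf n(0)$. ∎

Choose a smooth real $\chi$, supported in $[-1,1]$, with $\sum_{j\in\mathbb Z}\chi(s-j)^2=1$. Then $\|\chi\|=1$. The function $\tilde\chi(s)=2^{-1/2}\chi(s/2)$ satisfies the same identity, as one sees by separating even and odd $j$. Lemma 4.2 therefore provides $M_1,M_2$ with
$$M_1(s)\mathbf e_0=\sum_{|j|\le5}\tilde\chi(s+j)\mathbf e_j,\qquad M_2(s)\mathbf e_0=\sum_{|j|\le5}\chi(s-j)\mathbf e_j\qquad(|s|\le3).$$
These define our stretcher. Let $\Pi\phi(s)=\sum_{j\in\mathbb Z}(\chi\phi)(s-j)$, a function of period one.

**Lemma 4.3.** *If $\phi$ is supported in $[-3,3]$ and $m\ge1$, then*
$$\mathcal T_0^m\phi(s)=\chi(s)\,(\Pi\phi)(2^ms).$$
*In particular, $\mathcal T_0\chi=\chi$.*

*Proof.* We have $\mathcal DM_1(\phi\mathbf e_0)=\tilde\chi(s)\sum_j\phi(s-j)\mathbf e_j$, which is supported in $[-2,2]$. Its pointwise inner product with $M_2(s)\mathbf e_0$ is $\tilde\chi\,\Pi\phi$. Applying $\mathcal R$ proves the case $m=1$. The other cases follow because $\Pi(\chi c)=c$ whenever $c$ has period one. ∎

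### 4.2. Proof of Proposition 4.1

The family $\mathcal T_\delta$ is smooth in $\delta$ in operator norm. Each $\mathcal T_\delta\chi$ is supported in $[-3,3]$, so the same is true of the smooth function $\phi_1=\partial_\delta\mathcal T_\delta\chi|_{\delta=0}$.

Since $\|\mathcal T_\delta\chi\|$ is maximal at $\delta=0$, we have $\int\chi\phi_1=i\omega$ for a real $\omega$. Put $\tilde{\mathcal T}_\delta=e^{-i\omega\delta}\mathcal T_\delta$ and $\phi=\phi_1-i\omega\chi$. Then
$$\tilde{\mathcal T}_\delta\chi=\chi+\delta\phi+O(\delta^2),\qquad\|\tilde{\mathcal T}_\delta^m-\mathcal T_0^m\|\le Cm|\delta|.\tag{4.3}$$

The smooth periodic function $c=\Pi\phi$ has mean $\int\chi\phi=0$. Multiplication by $\chi$ is an isometry from $L^2(\mathbb R/\mathbb Z)$ to $L^2(\mathbb R)$. For each $l\ne0$, the exponentials $e^{2\pi il2^ms}$, $m\ge1$, are orthonormal. Lemma 4.3 thus gives
$$\Big\|\sum_{m=0}^{N-1}\mathcal T_0^m\phi\Big\|\le\|\phi\|+\sqrt N\sum_{l\ne0}|\hat c(l)|\le C\sqrt N.$$
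Telescoping and using (4.3), we get
$$\|\tilde{\mathcal T}_\delta^N\chi-\chi\|\le C\big(|\delta|\sqrt N+N^2\delta^2\big).$$

For $\delta\ne0$ and $N\le|\delta|^{-2/3}$, the right side is $O(|\delta|^{2/3})$. Any $L$ is a sum of at most $1+2L|\delta|^{2/3}$ such integers $N$. Since $\tilde{\mathcal T}_\delta$ is a contraction, (4.2) follows by the triangle inequality. The case $\delta=0$ is Lemma 4.3. ∎

## 5. Step two: measuring the speed (the model problem at unknown speed)

Let $G$ be two more than the number of modulators in the stretcher, and set $\Lambda=2^{1/G}$.

**Proposition 5.1.** *For any $t_0,t_0',\eta$ as in §3.2, there is a circuit with a surviving signal.*

We take $I=[1-\varepsilon,1+\varepsilon]$, with $\varepsilon$ small and fixed. Replacing $(A,b)$ by $(cA,b/c)$ in each modulator, we may assume that $\|A\|\le\eta/2$.

### 5.1. One period

The $m$th *period* consists of the cells $Gm\le n<G(m+1)$. Put $h_m=\varepsilon2^m$.

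Each track will be assigned a *guess* $z\in I$, independent of $v$. We write its signal at the entrance of cell $n$ as
$$(z/h_m)^{1/2}\phi(s),\qquad s=(zt-t_n)/h_m.\tag{5.1}$$
Given real numbers $a,j$ and a function $b$, choose the parameters
$$\tau=\frac{t_n'-t_n}z,\qquad\tau'=\frac{t_{n+1}-t_n'+jh_m}z,\qquad q=z^2a,\qquad b_n(y)=b\Big(\frac{y-t_n'}{h_m}\Big).\tag{5.2}$$
By (3.3), the cell then multiplies $\phi$ by
$$\exp\Big(ia(1+\delta)^{-2}b\big((1+\delta)s+\lambda\delta\big)\Big),\qquad\delta=\frac vz-1,\quad\lambda=\frac{t_n'}{h_m},$$
and translates it by $j$. Note that $\lambda$ depends only on $n$ modulo $G$, and that $b_n$ does not depend on $z$.

Consider eleven tracks with a common guess. After diagonalizing $A$, one cell performs one modulator, detuned as in (4.1). Another cell, with $a=0$, performs $\mathcal D$. Changing from $h_m$ to $h_{m+1}$ in (5.1) performs $\mathcal R$. Hence $G-1$ cells of each period perform $\mathcal U_\delta$, with the same numbers $\lambda$ in every period. They can do this on any number of disjoint groups of tracks at once, each group having its own guess. *Idle* tracks are given $a=j=0$.

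Signals supported in $|s|\le5$ at the start of a period stay in $|s|\le10$. They are back in $|s|\le5$ at the start of the next period. For small $\varepsilon$, all the support and size conditions of §3.2 therefore hold.

In the remaining cell, use the delays (5.2) with $j=0$. Let $b_n$ be a rescaled fixed cutoff equal to one within $\eta\Lambda^n/2$ of $t_n'$. For small $\varepsilon$, this cell just multiplies each track by $e^{iqv^{-2}}$, where $q\in[-\eta,\eta]$ is ours to choose. We call it the *measuring cell*.

### 5.2. Phase estimation

For $L\ge1$ and $0\le r<L$, let
$$F_{L,r}(v)=\frac1L\sum_{l=0}^{L-1}e^{il(\eta v^{-2}-2\pi r/L)}.$$
Then $\sum_r|F_{L,r}|^2=1$. Let $d_r(v)$ be the distance from $\eta v^{-2}$ to $2\pi r/L$ in $\mathbb R/2\pi\mathbb Z$. Let $z_{L,r}$ be a minimizer of $d_r$ on $I$.

**Lemma 5.2.** *Uniformly in $v\in I$, $L\ge1$ and $\delta_0>0$,*
$$\sum_{r:\ |v/z_{L,r}-1|>\delta_0}|F_{L,r}(v)|^2\le\frac C{L\delta_0}.$$

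*Proof.* Minimality gives $\eta|v^{-2}-z_{L,r}^{-2}|\le2d_r(v)$. So every term in the sum has $d_r(v)\ge c\delta_0$. Summing the geometric series gives $|F_{L,r}|\le\pi/(Ld_r)$. The points $2\pi r/L$ have spacing $2\pi/L$, so the claim follows when $L\delta_0\ge1$. Otherwise it is trivial. ∎

### 5.3. Proof of Proposition 5.1

Group the periods into consecutive *blocks*, the $k$th of which has $L_k=k^{28}$ periods. Write
$$\chi_{m,z}(t)=(z/h_m)^{1/2}\chi\big((zt-t_{Gm})/h_m\big).$$
Since $t_{Gm}/h_m$ is constant,
$$\|\chi_{m,z}-\chi_{m,z'}\|\le C|z-z'|\quad\text{uniformly in }m.\tag{5.3}$$

If block $k$ starts with period $m$, the signal entering it will be
$$\sum_\alpha c_\alpha(v)\,\chi_{m,z_\alpha}(t)\,\mathbf e_\alpha,\qquad\sum_\alpha|c_\alpha(v)|^2=1.\tag{5.4}$$
Here $\alpha$ runs over a set of *active* tracks, with guesses $z_\alpha$. For $k=1$ there is one track, and $c=z=1$.

**The block.** Write $L=L_k$ and $\delta_\alpha=v/z_\alpha-1$. The block does three things.

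1. It splits each active track by the isometry $\mathbf e_\alpha\mapsto L^{-1/2}\sum_{l=0}^{L-1}\mathbf e_{\alpha,l}$. The new tracks keep the guess $z_\alpha$.
2. In each period, it adjoins ten new empty tracks to each $(\alpha,l)$, with the same guess. It applies $\mathcal U_{\delta_\alpha}$ to these eleven tracks, with $(\alpha,l)$ in the role of $\mathbf e_0$. The ten extra tracks are idle from then on. In the measuring cell, $(\alpha,l)$ is given $q=\eta l/L$.
3. At the end, it applies the unitary discrete Fourier transform from $l$ to $r$, separately for each $\alpha$.

Inside the block, define $\psi_{n+1}=\mathcal C_n(v)\psi_n$. The signal entering the next block is defined to be (5.4), with active tracks $(\alpha,r)$ and
$$z_{\alpha,r}=z_{L,r},\qquad c_{\alpha,r}(v)=c_\alpha(v)\,e^{i\omega L\delta_\alpha}F_{L,r}(v).\tag{5.5}$$
Property (S1) holds by §5.1.

**Proof of (S3).** Only the ends of blocks contribute. Let $k\ge2$.

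Apart from the phase $e^{il\eta v^{-2}}$, part 2 of the block sends the pulse $\chi$ on track $(\alpha,l)$ to a unit vector $\Xi$ whose component on that track is $\mathcal T_{\delta_\alpha}^L\chi$. The rest of $\Xi$ lies on the idle tracks belonging to $(\alpha,l)$. By Proposition 4.1,
$$\|\Xi-e^{i\omega L\delta_\alpha}\chi\mathbf e_{\alpha,l}\|^2=2-2\operatorname{Re}\langle e^{i\omega L\delta_\alpha}\chi,\mathcal T_{\delta_\alpha}^L\chi\rangle\le C\min\big(1,\ |\delta_\alpha|^{2/3}+L|\delta_\alpha|^{4/3}\big).$$
The errors for different $(\alpha,l)$ are orthogonal.

If $|\delta_\alpha|\le L^{-6/7}$, the right side is $O(L^{-1/7})$. The other $\alpha$ have total weight $\sum|c_\alpha|^2=O(L^{-1/7})$. This follows from (5.5) and Lemma 5.2 for the previous block, since $L_{k-1}\asymp L_k$. Hence, up to an error of norm $O(L^{-1/14})$, the output of the block is
$$\sum_{\alpha,r}c_{\alpha,r}(v)\,\chi_{m+L,z_\alpha}\,\mathbf e_{\alpha,r}.$$

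It remains to replace $z_\alpha$ by $z_{L,r}$. Outside a set of pairs $(\alpha,r)$ of weight $O(L^{-1/7})$, both guesses are within $O(L^{-6/7})$ of $v$. By (5.3), the replacement also costs $O(L^{-1/14})$. So block $k$ contributes $O(k^{-2})$ to the sum in (S3), uniformly in $v$.

**Proof of (S2), and the number of tracks.** If cell $n$ lies in block $k\ge2$, then $n\ge ckL_k$. The number of tracks created so far is at most $e^{Ck\log k}=e^{o(n)}$.

By (5.5), $|\partial_v^ac_\alpha|\le(CkL_k)^a$. In the variables $(s,v)$, each period increases the largest $C^a$ norm of a component by at most a constant factor. Thus every fixed derivative is bounded by $C^{L_k}=e^{o(n)}$ throughout the block. Returning to $t$ by (5.1) gives (S2). ∎

## 6. Step three: beams and gratings (the transport equation)

**Proposition 6.1.** *Given $1<\Lambda\le2$, there are $t_0,t_0',\eta$ with the following property. For any circuit with a surviving signal, there exist $B\in S^{1-\mu}(\mathbb R)$, a smooth real $V^{\rm s}=O(\langle x\rangle^{-\gamma})$, times $\bar t_\ell\uparrow\infty$, and a function $u(t,x;v)$, defined for large $t$ and $v\in I$, such that:*

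1. *$u$ is smooth except for jumps at the times $\bar t_\ell$, and is supported in $C^{-1}t^\mu\le|x|\le Ct^\mu$;*
2. *$\|\partial_v^au(t)\|\le t^{o(1)}$ for $a\le2$, and $\|u(\bar t_\ell+)\|\to1$, both uniformly in $v$;*
3. *with $P_v$ as in (3.2), applied between the jumps,*
$$\int^\infty\sup_v\|P_vu(t)\|\,dt+\sum_\ell\sup_v\|u(\bar t_\ell+)-u(\bar t_\ell-)\|<\infty.$$

Fix $\sigma>0$ with
$$6\sigma\le1-\nu/2,\qquad3\sigma<1/\mu-\gamma.\tag{6.1}$$
The gratings will lie along the planes $x_1=R_\ell$, where $R_\ell=\rho^\ell$ and $\rho=\Lambda^{\mu/6}$. Only large $\ell$ are used. With $R=R_\ell$, the relevant scales are
$$T=R^{1/\mu}=R^{1+\nu/2},\qquad K=R^{-\nu/2}=R/T,\qquad w=R^{1-\sigma},\qquad D=R^{1-3\sigma}.$$
These are the time, the wave number, the width of a beam, and the thickness of a grating. The beams are wider than the parabolic scale $\sqrt T$, so the transverse Laplacian is an error term.

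Criticality enters through the identity $KT^{1-\mu}=1$. For $B\in S^{1-\mu}$ and $t\asymp T$, it gives
$$(T\partial_t)^a\partial_v^{a'}(K\beta)=O(1),\qquad\dot\beta=O(1/R).\tag{6.2}$$

### 6.1. The rays

A *leg* is a zero-energy classical trajectory for $V^{\rm l}$ that lies in the $(x_1,x_2)$-plane and joins two consecutive grating planes. Its transverse momentum $\xi e_2$ is constant, and its longitudinal momentum is $p(x_1)=(x_1^{-\nu}-\xi^2)^{1/2}$. Its duration is $\int dx_1/p$, and its transverse displacement is $\xi\int dx_1/p$.

For even $\ell$ and small $c$, the *detour of height* $c$ consists of two legs. It leaves the $x_1$-axis at plane $\ell$, reaches $x_2=cR_\ell$ at plane $\ell+1$, and returns to the axis at plane $\ell+2$. The formulas above show two things.

- The transverse momenta of its first and second legs have, respectively, positive and negative derivatives in $c$.
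- Its duration has positive derivative in $c$ when $c>0$.

Cell $n$ occupies the region between planes $6n$ and $6n+6$. Each track crosses it by three detours, of heights $c_1,c_2,c_3$. Let $\tau$ and $\tau'$ be the travel times before and after plane $6n+3$. Let $q\Lambda^{n(\mu-1)}$ be the jump in $\xi$ at that plane.

By scaling, the map
$$(c_1,c_2,c_3)\mapsto(\Lambda^{-n}\tau,\ \Lambda^{-n}\tau',\ q)$$
does not depend on $n$. Here $q$ depends only on $c_2$, $\tau$ only on $(c_1,c_2)$, and $\tau'$ only on $(c_2,c_3)$. So the map is a local diffeomorphism at $(c_*,0,c_*)$, for any small $c_*>0$. Fix $c_*$ so small that all nearby legs have $|\xi|\le K/10$ at both ends.

Let $(\bar\tau,\bar\tau',0)$ be the image of $(c_*,0,c_*)$, and set
$$t_0=\frac{\bar\tau+\bar\tau'}{\Lambda-1},\qquad t_0'=t_0+\bar\tau.$$
For small $\eta$, every triple $(\tau_j,\tau_j',q_j)$ allowed in a circuit is realized by heights within $O(\eta)$ of $(c_*,0,c_*)$.

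A *junction* is a point where legs meet. Each even plane has a single junction, on the axis. We perturb the heights to obtain the following property.

> **(Sep)** At each junction, the transverse momenta of all the legs, incoming and outgoing, differ pairwise by at least $KR^{-\sigma/2}$.

To achieve this, choose the detours one at a time, in order of increasing $\ell$. Each height must avoid $R^{o(1)}$ intervals of length $O(R^{-\sigma/2})$, one of them centered at zero. So it needs to move by at most $R^{-\sigma/2+o(1)}$. By (S2), the perturbed cells $\tilde{\mathcal C}_n$ satisfy
$$\|(\tilde{\mathcal C}_n(v)-\mathcal C_n(v))\psi_n\|\le R_{6n}^{-\sigma/2+o(1)}.$$
Hence (S3) remains true for them, and we drop the tildes. On each odd plane, the tracks now have separate junctions, at mutual distances $\gtrsim R^{1-\sigma/2}\gg w$.

### 6.2. The beams

Consider a leg $x'=X(x_1)$ starting at plane $\ell$. Let $S$ be the solution of $|\nabla S|^2=x_1^{-\nu}$ with $\partial_1S>0$ and
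$$S(R,X(R)+z)=\xi z_2+\tfrac12z\cdot Mz,\qquad z=(z_2,\dots,z_d).$$
The symmetric matrix $M$ is chosen as follows.

Transverse momentum is conserved along characteristics. So the linearization at $z=0$ of the characteristic map $z\mapsto x'(x_1)$ is
$$J(x_1)=1+Q(x_1)M,\qquad Q(x_1)=\int_R^{x_1}\big(p^{-1}+p^{-3}\xi^2e_2e_2^T\big).$$
Take $M=(\rho^{1-\sigma}-1)Q(\rho R)^{-1}$. All these matrices are diagonal, $J\ge1$ along the leg, and $J(\rho R)=\rho^{1-\sigma}$.

There are thus no caustics near the leg. By scaling and compactness, $S$ is smooth within a distance $cR$ of the closed leg, and $\partial^\alpha\nabla S=O(KR^{-|\alpha|})$ there, uniformly over all legs.

Fix a real $g\in C_c^\infty(\mathbb R^{d-1})$ of norm one, supported in the unit ball. Define
$$Z(x)=\det(wJ)^{-1/2}\,g\big((wJ)^{-1}(x'-X)\big),\qquad\theta(x_1)=\int_R^{x_1}\frac1p.$$
The *beam* carrying a function $f(t;v)$ along the leg is
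$$u_f=(\partial_1S)^{-1/2}e^{iS}F,\qquad F=Z(x)\,e^{-i\xi\beta(t)}f(t-\theta(x_1)).\tag{6.3}$$
Since $w_\ell\rho^{1-\sigma}=w_{\ell+1}$, all legs meeting at a junction have the same $Z$ on its plane.

We say that a function has *size* $\epsilon$ if it is bounded by $\epsilon R^{o(1)}(Rw^{d-1})^{-1/2}$, uniformly in $v$. All functions $f$ below obey the bounds (S2), so the beams have size $1$. Sums over tracks do not change sizes.

**Lemma 6.2.** *For $t\asymp T$, the function $(P_v+V^{\rm s})u_f$ has size $T^{-1}R^{-\sigma}$.*

*Proof.* Put $A=(\partial_1S)^{-1/2}Z$ and $\mathbf b=\nabla'S/\partial_1S$. Then
$$\nabla S\cdot\nabla A+\tfrac12(\Delta S)A=(\partial_1S)^{1/2}\big(\partial_1+\mathbf b\cdot\nabla'+\tfrac12\operatorname{div}'\mathbf b\big)Z.\tag{6.4}$$
The right side vanishes if $\mathbf b$ is replaced by its linearization $X'+J'J^{-1}(x'-X)$. On the support of $Z$, this replacement changes $\mathbf b$ by $O(w^2/R^2)$ and its divergence by $O(w/R^2)$. So (6.4), multiplied by $f$, has size $Kw/R^2=T^{-1}R^{-\sigma}$.

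By the eikonal equation, the other terms of $e^{-i(S-\xi\beta)}(P_v+V^{\rm s})u_f$ are
$$\dot\beta(\xi-\partial_2S)Af+i\Big(1-\frac{\partial_1S}p\Big)Af'+\tfrac12\Delta(Af)+i\dot\beta\,\partial_2(Af).$$
Across the beam, $\nabla S$ varies by $O(Kw/R)$. By (6.2), the first two terms have size $T^{-1}R^{-\sigma}$. The last two have size $w^{-2}=T^{-1}R^{\nu/2-1+2\sigma}$, which is smaller by (6.1). ∎

### 6.3. The gratings

Consider a junction $x_*$ on the plane $x_1=R$, together with an isometry $U$ from its incoming legs to its outgoing legs. Index the legs by $a,b,c$, and put $E_a=(\partial_1S_a)^{1/2}e^{iS_a}$.

Let $\Theta(x_1)$ be a fixed smooth function of $(x_1-R)/D$, equal to $0$ for $x_1\le R-D$ and to $\pi/2$ for $x_1\ge R+D$. Let $\zeta(x')$ be a fixed smooth cutoff in $(x'-x_*')/w$, equal to $1$ within $2w$ of $x_*'$ and to $0$ beyond $3w$. The *grating* at $x_*$ is the real potential
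$$V_*=\Theta'\zeta\sum_{a\text{ out}}\ \sum_{b\text{ in}}\big(iU_{ab}E_a\overline{E_b}-i\overline{U_{ab}}E_b\overline{E_a}\big).\tag{6.5}$$
It does not depend on $t$ or $v$. It satisfies
$$|V_*|\le R^{o(1)}K/D=R^{-1/\mu+3\sigma+o(1)}\le CR^{-\gamma}.\tag{6.6}$$

**Lemma 6.3.** *Suppose that beams $u_a$, as in (6.3), satisfy*
$$F_{\rm out}=UF_{\rm in}\quad\text{on the plane }x_1=R.\tag{6.7}$$
*Put*
$$u^0=\cos\Theta\sum_{b\text{ in}}u_b+\sin\Theta\sum_{a\text{ out}}u_a,$$
*and consider a time interval, with $t\asymp T$, during which $V^{\rm s}=V_*$ on the support of $u^0$. There is a corrector $u^1$, supported where one of the beams meets the slab $|x_1-R|\le D$, such that*
$$\|P_v(u^0+u^1)\|\le T^{-1}R^{-\sigma/2+o(1)}.$$
*The corrector and its $v$-derivatives have size $1$.*

*Proof.* A function of size $\epsilon$ supported in the beams has norm at most $\epsilon R^{o(1)}$. If it is also supported in the slab, its norm is at most
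$$\epsilon(D/R)^{1/2}R^{o(1)}=\epsilon R^{-3\sigma/2+o(1)}.$$
So the errors of Lemma 6.2 are acceptable. Errors in the slab are acceptable if they have size $K/w=T^{-1}R^\sigma$. By (6.1), this includes errors of size $R^\sigma D^{-2}$.

*Resonant terms.* Up to an error of size $D^{-2}$, the derivatives falling on $\Theta$ contribute
$$i\Theta'\Big(\cos\Theta\sum_{a\text{ out}}E_aF_a-\sin\Theta\sum_{b\text{ in}}E_bF_b\Big)\tag{6.8}$$
to $P_vu^0$. The product $V_*u^0$ is a sum of multiples of $E_a\overline{E_b}u_c$, with $a\ne b$. Since $\overline{E_b}u_b=F_b$, the terms with $c=b$ add up to
$$i\Theta'\Big(\cos\Theta\sum_{a\text{ out}}E_a(UF_{\rm in})_a-\sin\Theta\sum_{b\text{ in}}E_b(U^*F_{\rm out})_b\Big).\tag{6.9}$$
Both $F_{\rm out}-UF_{\rm in}$ and $F_{\rm in}-U^*F_{\rm out}$ vanish at $x_1=R$, by (6.7) and $U^*U=1$. Their $x_1$-derivatives have size $K^{1/2}/w$. Hence the difference of (6.8) and (6.9) has size $K/w$.

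*Nonresonant terms.* Each remaining term of $V_*u^0$ has the form $re^{i\Phi}$, where $\Phi=S_a-S_b+S_c$ and $a\ne b\ne c$. The amplitude $r$ has size $K/D$. Each spatial derivative of $r$ costs at most a factor $D^{-1}$, and each time derivative a factor $T^{-1}$.

The eikonal equation gives
$$\mathcal N:=\tfrac12\big(|\nabla\Phi|^2-x_1^{-\nu}\big)=(\nabla S_a-\nabla S_b)\cdot(\nabla S_c-\nabla S_b).$$
At $x_*$, the two factors are chords of the circular arc $\{(\sqrt{K^2-\xi^2},\xi):|\xi|\le K/10\}$. They are therefore nearly parallel or antiparallel. By (Sep), each has length at least $KR^{-\sigma/2}$. Across the grating they vary by only $O(KR^{-\sigma})$. Consequently
$$|\mathcal N|\gtrsim K^2R^{-\sigma}$$
on the grating, and each derivative of $1/\mathcal N$ costs at most a factor $O(R^{\sigma-1})=O(D^{-1})$.

Let $u^1$ be the sum of the functions $-(r/\mathcal N)e^{i\Phi}$. These have size $R^\sigma/(KD)\le1$, as do their $v$-derivatives. Applying $P_v$ to one of them produces $re^{i\Phi}$, which cancels the corresponding term of $-V_*u^0$. Every other resulting term, including the product with $V_*$, carries a further factor of at most $R^{o(1)}K/D$. Those terms have size $R^\sigma D^{-2}$, which is acceptable. ∎

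### 6.4. Proof of Proposition 6.1

Fix a large $n_0$, and set
$$B(y)=\sum_{n\ge n_0}\Lambda^{n(1-\mu)}b_n(y).$$
Then $B\in S^{1-\mu}$. Let $V^{\rm s}$ be the sum of the gratings at all junctions with $\ell\ge6n_0$. We use $U=U_n$ on plane $6n$, and the identity elsewhere. The gratings have disjoint supports, so $V^{\rm s}$ is smooth and is $O(\langle x\rangle^{-\gamma})$ by (6.6).

**The signals on the legs.** Consider the reference path with heights $(c_*,0,c_*)$ in every cell, timed to cross plane $6n$ at $t_n$. Let $\hat t_\ell$ be the time at which it crosses plane $\ell$. In particular, $\hat t_{6n+3}=t_n'$.

Let $\psi_n$ arrive at plane $6n$, and propagate it through cell $n$ by the rule (6.7). It crosses plane $\ell$ at times within $O(\eta)T_\ell$ of $\hat t_\ell$. If $\eta$ is small, then $\beta$ vanishes at those times unless $\ell=6n+3$. On that plane, (6.7) multiplies the signal on track $j$ by
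$$e^{i(\xi_{\rm out}-\xi_{\rm in})\beta(t)}=e^{iq_jv^{-2}b_n(vt)}.$$
So the signal arriving at plane $6n+6$ is exactly $\mathcal C_n(v)\psi_n$. All intermediate signals obey (S2), by (6.2).

**Definition of $u$.** Put $\bar t_\ell=(\hat t_\ell+\hat t_{\ell+1})/2$. For $\bar t_{\ell-1}<t<\bar t_\ell$, where $6n\le\ell<6n+6$, let $u$ be the sum of the functions $u^0+u^1$ of Lemma 6.3 over the junctions on plane $\ell$. Here we use the signals generated by $\psi_n$.

For small $\eta$, the support of $u$ stays strictly between the slabs $\ell-1$ and $\ell+1$ during this interval. So Lemma 6.3 applies and gives
$$\int_{\bar t_{\ell-1}}^{\bar t_\ell}\sup_v\|P_vu\|\,dt\le R_\ell^{-\sigma/2+o(1)},$$
which is summable. The support property follows from $R=T^\mu$. The bounds on $\partial_v^au$ follow from (S2), (6.2) and Lemma 6.3.

**Norms and jumps.** At time $\bar t_\ell$, the pulses are at distance $\gtrsim R_\ell$ from both neighboring planes. The correctors therefore vanish. The legs between these planes share an endpoint, so (Sep) shows that the beams are disjoint where the pulses lie. Integrating first in $x'$, and using $d\theta=dx_1/p$, we find
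$$\|u_f(\bar t_\ell)\|_{L^2(dx)}^2=\big(1+O(R_\ell^{-\sigma})\big)\|f\|_{L^2(dt)}^2.$$
Hence $\|u(\bar t_\ell\pm)\|\to1$.

There is no jump at $\bar t_\ell$ unless $\ell=6n+5$. In that case the same formula bounds the jump by $2\|\psi_{n+1}-\mathcal C_n(v)\psi_n\|$. These bounds are summable by (S3). ∎

## 7. Finishing the main proof

We now prove Theorem 2. Take $\Lambda=2^{1/G}$, then $t_0,t_0',\eta$ from Proposition 6.1, and then the circuit from Proposition 5.1. Proposition 6.1 supplies $B$, $V^{\rm s}$ and $u$, and (3.1) supplies $V^{\rm l}$ and $W$.

Let $\mathcal O$ be the ball of radius $\varepsilon$ about $e_2$. For $\mathbf v\in\mathcal O$, write $v=\mathbf v_2\in I$. Given $a\in C_c^\infty(\mathcal O)$, define
$$\Gamma(t,v)=\int_1^t\Big(\tfrac12\dot\beta(s)^2+\kappa^{-1}B'(vs)\Big)ds,\qquad Y(t,x,\mathbf v)=a(\mathbf v)\,e^{i\dot\beta x_2-i\Gamma}\,u(t,x;v),$$
and
$$\Psi_a(t,x,y)=t^{-d/2}e^{i|y|^2/2t}\,Y(t,x,y/t).$$
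For each $t$, the map $Y\mapsto\Psi_a$ preserves $L^2$ norms. The function $\Psi_a(t)$ is smooth and compactly supported in $\mathcal E_t$.

Since $\ddot\beta=B''(vt)$, a direct computation shows that $(i\partial_t-H)\Psi_a$ is the image under this map of
$$a\,e^{i\dot\beta x_2-i\Gamma}P_vu+\frac1{2t^2}\Delta_{\mathbf v}Y-\Big(W(t\mathbf v-\kappa x)-\kappa^{-1}B'(vt)+B''(vt)x_2\Big)Y.\tag{7.1}$$
We estimate the three terms.

- The norm of the first is integrable in $t$, by Proposition 6.1.
- On the support of $u$, the $v$-derivatives of $\dot\beta x_2$ are $O(1)$, and those of $\Gamma$ are $O(t^{1-\mu})$. So the second term has norm at most $t^{-2\mu+o(1)}$.
- For large $t$, (3.1) gives $W(t\mathbf v-\kappa x)=\kappa^{-1}B'(vt-\kappa x_2)$ on the support of $Y$. By Taylor's theorem, the bracket in the third term is $O(t^{-2-\mu}|x|^2)$. So that term has norm at most $t^{\mu-2+o(1)}$.

Since $1/2<\mu<1$, all three norms are integrable. The jumps of $\Psi_a$ have summable norms, again by Proposition 6.1. Therefore the limit
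$$\Omega a=\lim_{t\to\infty}e^{itH}\Psi_a(t)$$
exists. Evaluating along the times $\bar t_\ell$ gives $\|\Omega a\|=\|a\|$, so $\Omega$ extends to a linear isometry on $L^2(\mathcal O)$.

Finally, $\|e^{-itH}\Omega a-\Psi_a(t)\|\to0$. This proves (2.2) for $a\in C_c^\infty(\mathcal O)$, and the general case follows by density. ∎

## Notation

- $\mu,\nu,\gamma$ are the decay exponents of $W$, $V^{\rm l}$ and $V^{\rm s}$.
- $v$ is the $e_2$-component of $y/t$. In §5, $z$ is a guess for it, and $\delta=v/z-1$.
- $\ell,n,m,k$ index planes, cells, periods and blocks. A cell has six planes, a period has $G$ cells, and block $k$ has $k^{28}$ periods.
- $R,T,K,w,D$ are the scales defined after (6.1).
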